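\documentclass[12pt, leqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hmargin=3cm,vmargin=3.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\brak}[1]{\langle #1\rangle}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\Js}{J^{\sharp}}
\newcommand{\Jf}{J^{\flat}}
\newcommand{\Gv}{\Gamma_{\parallel}}
\newcommand{\Gh}{\Gamma_{=}}
\DeclareMathOperator{\Tait}{Tait}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}

\title{The dodecahedron and Kronheimer--Mrowka theories}
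\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The dodecahedral web has $60$ Tait colorings. We show that its combinatorial and instanton homologies have dimensions $58$ and $64$, which disproves the Kronheimer--Mrowka Tait coloring conjecture. We also find the exact locus over which all Khovanov--Robert state spaces are locally free, and prove that the two theories agree on closed foams in $\R^3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper compares two homology theories of planar trivalent graphs, or webs, with the number of Tait colorings. Both are defined over the field $\kk$ with two elements. The first is the $SO(3)$ instanton homology $\Js$ of Kronheimer and Mrowka~\cite{KM1}. They proved that it is nonzero on bridgeless webs and conjectured that $\dim\Js(\Gamma)$ is the number $\Tait(\Gamma)$ of Tait colorings of $\Gamma$ \cite[Conjecture 1.2]{KM1}. This would imply the four-color theorem.

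The second theory, $\Jf$, comes from a combinatorial evaluation of closed foams. It was proposed in~\cite{KM1} and shown to be well defined by Khovanov and Robert~\cite{KR1}, who adapted a formula of Robert and Wagner~\cite{RW}. Khovanov and Robert also attached to $\Gamma$ a finitely generated module $\brak{\Gamma}_R$ over the ring $R=\kk[E_1,E_2,E_3]$ of symmetric polynomials, its state space. They proved that it becomes projective of rank $\Tait(\Gamma)$ when the discriminant $E_1E_2+E_3$ is inverted, and asked whether it is always free.

It follows from \cite{KR1,KM3} that
\[
\dim\Jf(\Gamma)\le\Tait(\Gamma)\le\dim\Js(\Gamma).
\]
Both inequalities are equalities if $\Gamma$ can be dismantled by removing faces with at most four sides. The smallest bridgeless web not covered by this is the one-skeleton $W$ of the dodecahedron. Kronheimer and Mrowka showed that $\dim\Jf(W)\ge58$ and $\dim\Js(W)\le68$ \cite{KM1,KM2}. Boozer's computer experiments~\cite{Bo1} suggested that $58$ is the true value of the first dimension, and he later showed, using a larger web, that $\Jf$ and $\Js$ are different functors~\cite{Bo2}. In~\cite{KR2} the class of foams is enlarged so that $W$ acquires a free state space of rank $60$. As far as we know, neither inequality had been shown to be strict for any planar web. We prove, without a computer, that
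\[
\dim\Jf(W)=58,\qquad \Tait(W)=60,\qquad \dim\Js(W)=64 .
\]

In Section~\ref{sec:foams} we recall foam evaluation and show how to remove interior balls from the complement of a foam. An Euler characteristic count then reduces all foams of negative degree bounding $W$ to two families. In Section~\ref{sec:dodec} we use this to determine $\brak{W}_R$ and $\Jf(W)$, see Theorem~\ref{thm:W}. The module $\brak{W}_R$ is not free.

In Section~\ref{sec:local} we extend the projectivity theorem of~\cite{KR1} as far as it can be extended. All state spaces are locally free wherever the three variables are not all equal, and $\brak{W}_R$ fails to be free at every other point, see Theorem~\ref{thm:locfree}. The same method shows that $\Js$ and $\Jf$ agree on closed foams in $\R^3$, see Theorem~\ref{thm:closed}. This is Conjecture 8.10 of~\cite{KM1}. The method rests on the eigenspace decomposition introduced in~\cite{KM3}.

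In Section~\ref{sec:instanton} we compute $\Js(W)$, see Theorem~\ref{thm:64}. The preceding results and the octahedral diagram of~\cite{KM2} leave a single $2\times2$ matrix undetermined. Three of its entries vanish because instantons have nonnegative action, an idea familiar from the filtered Floer homology of Fintushel and Stern~\cite{FS}. The fourth vanishes because of the deformation of $\Js$ constructed in~\cite{KM3}.

Theorems~\ref{thm:W} and~\ref{thm:locfree} use no gauge theory. The gauge-theoretic results of Kronheimer and Mrowka on which the other two theorems depend are stated in Sections~\ref{sec:review} and~\ref{sec:triangles}.

\section{Foams and state spaces}\label{sec:foams}

\subsection{Evaluation}

We follow the conventions of~\cite{KR1}. Webs lie in the plane or in $S^2$, and foams lie in three-space unless stated otherwise. A foam has facets, seams and seam vertices, and its facets may carry dots. We view a foam $U$ from the empty web to $\Gamma$ as lying in a ball, with $\Gamma$ on the boundary sphere. Its degree is
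\[
\deg U=2|d(U)|-2\chi(U)-\chi(s(U)),
\]
where $d(U)$ is the set of dots and $s(U)$ is the seam graph.

A coloring $c$ of $U$ labels the facets by $1,2,3$, with distinct labels along each seam. The facets labeled $i$ or $j$ form a surface $U_{ij}(c)$. For a Tait coloring $t$ of $\Gamma$, put
\[
\brak{U,t}=\sum_{c\text{ extending }t}\ \frac{\prod_{\text{dots }\delta}X_{c(\delta)}}{\prod_{i<j}(X_i+X_j)^{\chi(U_{ij}(c))/2}},\qquad \deg X_i=2 .
\]
This is homogeneous of degree $\deg U$. For a closed foam it is the evaluation $\brak{U}\in R$. By \cite[Section 3.2]{KR1}, if $t$ has $m_{ij}$ cycles colored $i$ and $j$, then
\begin{equation}\label{eq:integral}
\brak{U,t}\prod_{i<j}(X_i+X_j)^{m_{ij}/2}\ \in\ \kk[X_1,X_2,X_3],
\end{equation}
and the closed foam obtained by gluing $U$ to the mirror image of $V$ evaluates to
\begin{equation}\label{eq:pairing}
(U,V)=\sum_t\brak{U,t}\brak{V,t}.
\end{equation}
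The state space $\brak{\Gamma}_R$ is the free $R$-module on foams into $\Gamma$ modulo the kernel of this form. It is torsion-free of rank $\Tait(\Gamma)$. Applying a homomorphism $R\to S$ to the form before dividing by the kernel gives $\brak{\Gamma}_S$. In particular $\Jf(\Gamma)=\brak{\Gamma}_\kk$, where all $E_i$ are sent to $0$.

One of the variables is superfluous. Let $x_i=X_i+E_1$, so that $x_1+x_2+x_3=0$, and put
\begin{align*}
B&=\kk[x_1,x_2], & \nn&=(x_1,x_2)\subset B,\\
R_0&=B^{S_3}=\kk[w_2,w_3], & \mm&=(w_2,w_3)\subset R_0 .
\end{align*}
Here $w_2=E_1^2+E_2$ and $w_3=E_1E_2+E_3$ are the elementary symmetric functions of $x_1,x_2,x_3$. They have degrees $4$ and $6$, and $R=R_0[E_1]$. Replace each dot $\bullet$ by $\bullet+E_1$. This does not change the $R$-span of foams, and it replaces $X_i$ by $x_i$ in the formulas above. From now on dots have this meaning, and $\brak{\Gamma}$ denotes the resulting state space over $R_0$. Thus $\brak{\Gamma}_R=\brak{\Gamma}\otimes_\kk\kk[E_1]$.

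\subsection{Local relations and direct sum decompositions}\label{sec:relations}

We use the following relations from \cite[Section 2.5]{KR1}.

The \emph{dot relations} say that $\bullet^3=w_2\bullet+w_3$ on a facet, and that the elementary symmetric functions of the three dots around a seam are $0,w_2,w_3$. \emph{Neck-cutting} writes a tube as a combination of pairs of dotted disks. \emph{Bubble removal} writes a facet carrying a dotted bubble as a combination of dotted facets. \emph{Vertex removal} replaces a neighborhood of a seam joining two distinct seam vertices by the product of an interval and a triangle with three legs. This last relation holds coloring by coloring.

Four webs that differ in a disk, where they look like their subscripts, are related by a zip, a flip with one seam vertex, an unzip and a saddle:
\begin{equation}\label{eq:square}
\Gv\xrightarrow{\ \zeta\ }\Gamma_I\xrightarrow{\ \tau\ }\Gamma_H\xrightarrow{\ \upsilon\ }\Gh\xrightarrow{\ \sigma\ }\Gv .
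\end{equation}
The degrees are $1,1,1,2$. A star denotes the reversed foam, which induces the adjoint map. The reversed sequence is (\ref{eq:square}) turned through a right angle. Both sequences give $4$-periodic complexes of state spaces, which are exact after inverting $w_3$ \cite[Section 4.3]{KR1}. Labeling the four ends by compass directions, we have
\begin{equation}\label{eq:composites}
\zeta\zeta^*=\bullet_{NW}+\bullet_{SE},\qquad \tau^*\tau=\bullet_{NW}+\bullet_{SW},\qquad \zeta^*\zeta=\bullet_{NW}+\bullet_{NE}.
\end{equation}
The first two relations are in \cite[Section 2.5]{KR1}. For the third, a coloring of the two strands by $i$ and $j$ extends over $\zeta^*\zeta$ only if $i\ne j$. It then lowers $\chi(U_{ij})$ by $2$ and leaves the other two Euler characteristics unchanged.

Let $[2]=q+q^{-1}$ and $[3]=q^2+1+q^{-2}$. By \cite[Section 3.3]{KR1}, a circle, a digon or a triangle can be removed from a web at the cost of a factor $[3]$, $[2]$ or $1$ in its state space, and a square gives the direct sum over its two smoothings. These isomorphisms and their inverses are given by foams. A web is \emph{reducible} if these operations take it to copies of the empty web. The state space of a reducible web therefore has a basis of foams with invertible Gram matrix. Bipartite webs are reducible using only circles, digons and squares.

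\subsection{Regions of a foam}

Let $\Gamma$ be a connected web with vertices and $U$ a foam into $\Gamma$. The \emph{regions} of $U$ are the closures of the components of its complement in the ball. A region is \emph{interior} if it misses the boundary sphere.

Identify the three colors with the nonzero elements of $\kk^2$. A coloring of $U$ gives a labeling of the regions by $\kk^2$, unique up to translation, in which the color of a facet is the difference of the labels on its two sides. So if $U$ is colorable, the local pieces of the complement near any point lie in distinct regions, and the regions are embedded $3$-manifolds. If $U$ is also connected, each region $A$ has connected boundary, by Alexander duality. Then $\chi(A)\le1$, with equality only if $A$ is a ball.

\begin{lemma}[Ball removal]\label{lem:balls}
The module $\brak{\Gamma}$ is spanned by connected colorable foams in which no interior region is a ball.
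\end{lemma}

\begin{proof}
We use induction on the number of regions. A foam without colorings is zero. A closed component can be replaced by its evaluation, and this does not increase the number of regions.

Suppose that $U$ is connected and colorable and that an interior region $A$ is a ball. Let $A'$ be a regular neighborhood of $A$, and let $\Gamma'=U\cap\partial A'$. The faces of $\Gamma'$ are properly colored by the three labels different from that of $A$. These labels appear in opposite cyclic orders at the two ends of an edge, so $\Gamma'$ is bipartite.

Expand $U\cap A'$ in the basis of $\brak{\Gamma'}$ obtained from the circle, digon and square decompositions. Every region of a basis foam meets $\partial A'$, because every region of each elementary cobordism used to build it meets the outgoing end. Hence $U$ is a combination of foams with fewer regions.
\end{proof}

For a region $A$, let $t_A$ be the number of seam vertices on it and $k_A$ the number of faces of $\Gamma$ that it contains.

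\begin{lemma}\label{lem:degree}
For a colorable foam $U$ into $\Gamma$,
\[
\deg U=2|d(U)|+\sum_A\Big(\frac{t_A}{4}+k_A-2\chi(A)\Big).
\]
\end{lemma}

\begin{proof}
The web has $k=\sum k_A$ faces and $2k-4$ vertices, and $U$ has $t=\frac14\sum t_A$ seam vertices. So $\chi(s(U))=k-2-t$. The ball is the union of a regular neighborhood of $U$ and a copy of each region $A$, attached along a surface of Euler characteristic $2\chi(A)-k_A$. So $\chi(U)=1-k+\sum\chi(A)$. Substitute these in the definition of the degree.
\end{proof}

\section{The state space of the dodecahedron}\label{sec:dodec}

\subsection{Boundary colorings}

We name the twelve faces of $W$ as follows, listing the neighbors of each in cyclic order.
\[
\begin{array}{llll}
l:\ r,u,a,b,v & r:\ l,v,d,c,u & u:\ l,r,c,u',a & v:\ r,l,b,v',d\\
a:\ l,u,u',l',b & b:\ l,a,l',v',v & c:\ r,d,r',u',u & d:\ r,v,v',r',c\\
l':\ a,u',r',v',b & r':\ c,d,v',l',u' & u':\ u,c,r',l',a & v':\ v,b,l',r',d
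\end{array}
\]
Let $e$ be the edge between $l$ and $r$. Its ends lie on $u$ and $v$. From now on (\ref{eq:square}) is formed at $e$ whenever $W$ is under discussion, with $\Gamma_I=W$.

The web $W$ has $60$ Tait colorings, and in each of them any two colors form a single cycle~\cite{KR2}. Their ten $S_3$-orbits correspond to the following four-colorings of the faces, given by their color classes.
\[
\begin{array}{r|llll@{\qquad\quad}r|llll}
1& l'uv& r'br& u'dl& v'ac & 6& l'cl& r'av& u'v'r& bdu\\
2& l'uv& r'ar& u'bd& v'cl & 7& l'du& r'av& u'br& v'cl\\
3& l'cl& r'uv& u'bd& v'ar & 8& l'du& r'br& u'v'l& acv\\
4& l'dl& r'uv& u'br& v'ac & 9& l'dl& r'bu& u'v'r& acv\\
5& l'cv& r'ar& u'v'l& bdu & 10& l'cv& r'bu& u'dl& v'ar
\end{array}
\]
Choose representatives $t_1,\dots,t_{10}$ that agree at the vertex common to $l',r',u'$.

Let $N$ be the free $B$-module on generators $n_1,\dots,n_{10}$ of degree $-3$. By (\ref{eq:integral}), a foam $U$ into $W$ has a vector
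\[
[U]=\sum_i w_3^{1/2}\brak{U,t_i}\,n_i\in N
\]
of degree $\deg U$. By (\ref{eq:pairing}), foams pair as their vectors do under the form
\[
\Big(\sum_i p_in_i,\ \sum_i p_i'n_i\Big)=\frac1{w_3}\sum_i\sum_{\pi\in S_3}\pi(p_ip_i').
\]
With this form $N$ is the orthogonal sum of ten copies of the state space of the theta web. In particular $N$ is free of rank $60$ over $R_0$ and the form is perfect.

Let $L\subset N$ be the span of the vectors of foams. It is a $B$-submodule, since $x_1,x_2,x_3$ act as the dots at the chosen vertex. Let $\epsilon\colon N\to\kk$ be the sum of the constant terms of the ten coordinates.

\begin{theorem}\label{thm:W}
We have $\brak{W}\cong L=\ker\epsilon$. Consequently $\brak{W}_R\cong R^{59}\oplus\mm R$ is not free, and $\Jf(W)$ has graded dimension
\[
9q^{-3}+20q^{-1}+20q+9q^3 .
\]
In particular $\dim\Jf(W)=58$.
\end{theorem}

The proof occupies the rest of this section.

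\subsection{Foams ending in a zip or a flip}

Put
\[
N_1=\bigoplus_{i\le4}Bn_i,\qquad N_2=\bigoplus_{i\ge5}Bn_i,\qquad M_j=N_j\cap\ker\epsilon .
\]
The faces $u$ and $v$ have the same color exactly in rows $1$ to $4$. So the vector of a foam ending in $\zeta$ lies in $N_1$, and that of a foam ending in $\tau^*$ lies in $N_2$.

Such foams are recognized by the facet containing $e$. If this facet is an undotted disk bounded by $e$ and one seam, the foam ends in $\zeta$. If it is an undotted disk bounded by $e$ and two seams meeting at a seam vertex, the foam ends in $\tau^*$. In both cases the last factor is the part of the foam in a regular neighborhood of the union of the disk and the boundary sphere.

\begin{lemma}\label{lem:lower}
The span of the vectors of foams ending in $\zeta$ contains $M_1$, and that of foams ending in $\tau^*$ contains $M_2$. Moreover $L\supset\ker\epsilon$.
\end{lemma}

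\begin{proof}
Let $T$ be a triple of faces in the table. Form a foam $U_T$ from a collar $W\times[0,1]$ by attaching at its inner end the nine faces not in $T$. Foams of this kind were used for the lower bound in~\cite{KM1}. The foam $U_T$ has five seam vertices and ten regions, all balls, so its degree is $-3$. A coloring of the faces extends to $U_T$ exactly when $T$ is a color class, and it then extends uniquely. The corresponding coordinate is a nonzero polynomial of degree $0$. Hence $[U_T]=n_i+n_j$, where $i$ and $j$ are the two rows containing $T$.

The facet of $U_T$ containing $e$ is a disk. For $T=l'uv$ and $r'uv$ it has no seam vertex. For $T=u'bd$ it has two, and vertex removal along the seam joining them leaves none. So $n_1+n_2$, $n_2+n_3$ and $n_3+n_4$ come from foams ending in $\zeta$. For $T=bdu$, $r'av$, $l'du$, $acv$ and $r'bu$ the facet has one seam vertex. So $n_5+n_6,\dots,n_9+n_{10}$ come from foams ending in $\tau^*$.

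Both spans are stable under a dot on any edge $e'$ of $W$. For $e'\ne e$ the dot slides through the last factor, and a dot on $e$ is the sum of two neighboring dots. We have
\[
(\bullet_{e'}+x_{t_j(e')})(n_i+n_j)=(x_{t_i(e')}+x_{t_j(e')})\,n_i .
\]
As $e'$ ranges over the edges where $t_i$ and $t_j$ differ, at least two different pairs $\{t_i(e'),t_j(e')\}$ occur. Otherwise $t_i$ and $t_j$ would have one color class in common. Its complement is a single cycle through the chosen vertex, so we would have $t_i=t_j$. Thus a span that contains $n_i+n_j$ contains $\nn n_i$, and the first assertion follows.

Finally, $T=r'br$ gives $n_1+n_8$, which together with $M_1$ and $M_2$ spans $\ker\epsilon$.
\end{proof}

Since $L$ has full rank, the form on it is nondegenerate, and we may identify $\brak{W}$ with $L$.

For a graded $R_0$-module $M$, let $h(M)$ be its Hilbert series divided by that of $Bn_1$. A free module $M$ then has graded rank $[2][3]\,h(M)$. We write $h(\Gamma)$ for $h(\brak{\Gamma})$.

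\begin{lemma}\label{lem:ranks}
The webs $\Gv$, $\Gamma_H$ and $\Gh$ are reducible, and
\[
h(\Gv)=3[2],\qquad h(\Gamma_H)=6[2],\qquad h(\Gh)=[2]+([2]^2+2).
\]
Their state spaces have ranks $36$, $72$ and $48$.
\end{lemma}

\begin{proof}
Smoothing a square face deletes it and merges two opposite neighbors. We name a smoothing by the pair that is merged. The theta web and the tetrahedron have $h=1$. One application of the square decomposition gives $h=2[2]$ for the cube and $h=[2]^2+1$ for the pentagonal prism.

In $\Gv$ the faces $u$ and $v$ are merged, and $l,r$ are triangles. Removing them leaves a web $\Delta$, in which the ring of faces $u',a,b,v',d,c$ separates $u$ from $l'$ and $r'$. The face $a$ is a square. In the smoothing $u=l'$ we remove the digon $b$ and then the triangles $u',c,d$, and obtain $[2]$. In the smoothing $u'=b$ we remove the triangle $l'$ and obtain the cube. So $h(\Gv)=h(\Delta)=3[2]$.

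In $\Gamma_H$ the face $l$ is a square, and its two smoothings are mirror images. In the smoothing $u=b$ we remove the triangle $a$. This leaves a copy of $\Delta$, with ring $v,r,c,u',l',v'$.

In $\Gh$ the faces $l$ and $r$ are merged into a face $z$, and $u$ is a square. In the smoothing $z=u'$ we remove the triangles $a,c$ and obtain the pentagonal prism. In the smoothing $a=c$ we remove the triangle $u'$ and then smooth the square $z$. For $a=v$, removing the triangles $b,d$ leaves the tetrahedron. For $b=d$, removing the digon $v$ and the triangles $a,v'$ gives $[2]$.
\end{proof}

\begin{prop}\label{prop:presentations}
The following sequences are exact:
\begin{gather*}
\brak{\Gh}\xrightarrow{\ \sigma\ }\brak{\Gv}\xrightarrow{\ \zeta\ }M_1\longrightarrow0,\\
\brak{\Gh}\xrightarrow{\ \upsilon^*\ }\brak{\Gamma_H}\xrightarrow{\ \tau^*\ }M_2\longrightarrow0.
\end{gather*}
\end{prop}

\begin{proof}
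We know that $M_1\subset\im\zeta\subset N_1$ and $M_2\subset\im\tau^*\subset N_2$. So $\zeta$ and $\tau^*$ have ranks $24$ and $36$. By exactness after inverting $w_3$, the maps $\sigma$ and $\upsilon^*$ have ranks $12$ and $36$.

The modules $\brak{\Gv}$ and $\brak{\Gamma_H}$ lie in even degrees. The module $\brak{\Gh}$ is the sum of an even part, with $h=[2]$ and rank $12$, and an odd part, with $h=[2]^2+2$ and rank $36$. As $\sigma$ has degree $2$, it kills the odd part, and by its rank it is injective on the even part. Likewise $\upsilon^*$ kills the even part and is injective on the odd part. Therefore
\begin{align*}
q\,h(\coker\sigma)&=3q[2]-q^3[2]=4-(1-q^2)^2=h(M_1),\\
q\,h(\coker\upsilon^*)&=6q[2]-q^2([2]^2+2)=6-(1-q^2)^2=h(M_2).
\end{align*}
Each cokernel surjects, with degree $1$, onto a module containing the corresponding $M_j$. Comparing dimensions in each degree shows that it maps isomorphically onto $M_j$.
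\end{proof}

\subsection{Foams of negative degree}

\begin{lemma}\label{lem:upper}
We have $L\subset\ker\epsilon$.
\end{lemma}

\begin{proof}
Let $U$ be as in Lemma~\ref{lem:balls}. If $\deg U\neq-3$ then $\epsilon[U]=0$, so assume that $\deg U=-3$. Some region $A$ makes a negative contribution in Lemma~\ref{lem:degree}. It is a ball, hence not interior, and so $k_A=1$ and $t_A\le3$.

The sphere $\partial A$ is the union of a pentagonal face of $W$ and a disk. The seams form a graph in this disk with five legs and at most three trivalent vertices. No component has exactly one leg, since the same facet would lie on both sides of that leg and $U$ is colorable. A component with $m$ legs has at least $m-2$ vertices, and its number of vertices is congruent to $m$ modulo $2$. There are thus two possibilities.
\begin{itemize}
\item One component has all five legs. It is a tree, and two consecutive legs meet at a vertex.
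\item One component has two consecutive legs and another has the remaining three. Either the first is an arc or the second is a tripod.
\end{itemize}
In all cases some edge of the pentagon lies on a boundary circle of a facet that consists of this edge and either one seam or two seams. The symmetries of $W$ are transitive on edges and preserve $\epsilon$, so we may assume that the edge is $e$.

A curve in the facet parallel to this circle bounds a disk in the ball $A$. Neck-cutting along it turns the facet containing $e$ into a disk, and the dot relations move any dots off this disk. So $U$ is a combination of foams ending in $\zeta$ or $\tau^*$. By Proposition~\ref{prop:presentations} its vector lies in $\ker\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:W}]
Lemmas~\ref{lem:lower} and~\ref{lem:upper} give $\brak{W}=L=\ker\epsilon$. Complete $n_1$ to a homogeneous $R_0$-basis of $N$ by elements of $\ker\epsilon$. This shows that $L\cong R_0^{59}\oplus\mm n_1$.

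The space $\Jf(W)$ is the image of $L$ in $N/\mm N$, divided by the kernel of the form on this image. The space $N/\mm N$ has graded dimension $10[2][3]$ and a nondegenerate form. The image of $L$ is a hyperplane which omits one dimension in degree $-3$. Its orthogonal complement is a line in degree $3$, and so lies in the hyperplane. Dividing by this line gives the stated graded dimension.
\end{proof}

\section{Double roots and the evaluation of closed foams}\label{sec:local}

\subsection{Thin and thick facets}\label{sec:thin}

Let $\KK$ be a field of characteristic two. Consider a base change $R_0\to\KK$ with $w_2\mapsto P\ne0$ and $w_3\mapsto0$. Then $\bullet^3=P\bullet$, so $1+\bullet^2/P$ and $\bullet^2/P$ are complementary idempotents, as in~\cite{KM3}. Call a facet or edge \emph{thin} if it carries the first and \emph{thick} if it carries the second. A dot is zero on a thin facet and invertible on a thick one.

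Every foam is the sum of the foams obtained by declaring each facet thin or thick. By the dot relations, a term vanishes unless exactly one facet along each seam is thin. The dots on the two thick facets along a seam are then equal. In the same way $\brak{\Gamma}_\KK$ is a direct sum over the choices of thin edges with one thin edge at each vertex. The thick edges form disjoint cycles, and we call the thin half-edges attached to a cycle its legs.

Suppose that the middle edge of $\Gamma_I$ is thick. If its two legs lie on the same side, then $\zeta\zeta^*$ and $\zeta^*\zeta$ are invertible on the corresponding summands, by (\ref{eq:composites}). So the unzip is an isomorphism, and it detaches both legs from the cycle. If the legs lie on opposite sides, then $\tau^*\tau$ and $\tau\tau^*$ are invertible. So the flip is an isomorphism, and it moves the legs past each other. Repeating these moves, we can leave a thick cycle with at most one leg on each side. We call this \emph{clearing} the cycle. It preserves the parity of the number of legs on each side.

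\begin{theorem}\label{thm:locfree}
Let $\pp$ be a prime ideal of $R$. If $\pp$ does not contain both $E_1^2+E_2$ and $E_1E_2+E_3$, then the localization of $\brak{\Gamma}_R$ at $\pp$ is free of rank $\Tait(\Gamma)$ for every web $\Gamma$. If $\pp$ contains both, the localization of $\brak{W}_R$ is not free.
\end{theorem}

\begin{proof}
The second statement follows from Theorem~\ref{thm:W}, since $\mm R_\pp$ has height two and so is not principal. For the first we may work over $R_0$. If $w_3\notin\pp$, it is the projectivity theorem of \cite[Section 4.3]{KR1}. Otherwise the residue field $\KK$ of $\pp$ is as above.

We claim that the dimension of each summand of $\brak{\Gamma}_\KK$ is the number of Tait colorings in which the thin edges are exactly those of color $3$. This number depends only on the number of thick cycles and the parities of their lengths, so clearing preserves it. Clear all cycles. If a leg remains, it is a bridge, and both numbers are zero. Otherwise the web is a union of circles. A thin circle contributes a factor $1$ to both numbers, and a thick circle a factor $2$.

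Hence $\dim\brak{\Gamma}_\KK=\Tait(\Gamma)$, and there are $\Tait(\Gamma)$ foams whose Gram determinant is not in $\pp$. They span a free orthogonal summand of the localization. Its complement is torsion-free of rank zero, and so vanishes.
\end{proof}

\subsection{Instanton homology with local coefficients}\label{sec:review}

Let $\Lambda=\kk[T_1^{\pm1},T_2^{\pm1},T_3^{\pm1}]$ and
\[
P=T_1T_2T_3+T_1T_2^{-1}T_3^{-1}+T_1^{-1}T_2T_3^{-1}+T_1^{-1}T_2^{-1}T_3 .
\]
Make $\Lambda$ an $R_0$-algebra by $w_2\mapsto P$, $w_3\mapsto0$. In~\cite{KM3} a web $K\subset\R^3$ is assigned a free $\Lambda$-module of finite rank with a differential. Its generators are the critical points of a perturbed Chern--Simons functional on the union of $K$ and an auxiliary marked theta graph. Tensoring with a $\Lambda$-algebra $S$ and taking homology gives $\Js(K;S)$. This is functorial for dotted foams in $\R^4$, and $\Js(\emptyset;S)=S$. Setting $T_i=1$ sends $P$ to $0$ and gives a complex $C(K)$ with homology $\Js(K)$. We use the following facts.

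\begin{enumerate}
\item[(G1)] The dot relations hold in $\Js(-;\Lambda)$, and for a planar web this module has rank $\Tait(\Gamma)$ \cite{KM3}.
\item[(G2)] We have $\dim\Js(\Gamma)=\Tait(\Gamma)$ for reducible webs. The evaluations $\Js$ and $\Jf$ agree on dotted spheres, on dotted theta foams, and on the suspension of the tetrahedral web with dots on the three facets along one seam \cite[Sections 5 and 6]{KM1}.
\item[(G3)] For a closed foam $\Phi\subset\R^4$ with $t$ seam vertices, the moduli space of action $\kappa$ used to define $\Js(\Phi)$ has formal dimension
\[
8\kappa+\chi(\Phi)+\tfrac12\,\Phi\cdot\Phi-\tfrac12\,t,
\]
and each dot cuts it down by one \cite[Sections 2 and 3]{KM1}.
\end{enumerate}

A foam $F\subset\R^3$ is fixed by a reflection of $\R^4$, so $F\cdot F=0$. After cutting down by the dots, the dimension in (G3) is then
\begin{equation}\label{eq:dimension}
8\kappa-\tfrac12\deg F .
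\end{equation}
Instantons have $\kappa\ge0$, with equality only if they are flat. For the perturbed equations, $\kappa$ is bounded below by a constant that tends to zero with the perturbations.

\subsection{Comparison of evaluations}

\begin{theorem}\label{thm:closed}
For every closed foam $F\subset\R^3$, the element $\Js(F;\Lambda)$ is the image of $\brak{F}$ in $\Lambda$. In particular $\Js(F)=\Jf(F)$.
\end{theorem}

\begin{proof}
It suffices to compare the two evaluations in the field of fractions $\KK$ of $\Lambda$.

\emph{Step 1: three basic foams.} By (\ref{eq:dimension}), $\Js(F;\Lambda)=0$ if $\deg F<0$. If $\deg F=0$, the solutions counted have $\kappa=0$. For small perturbations they are nearly flat, so their weight in the local system is $1$, and $\Js(F;\Lambda)=\Js(F)$.

The dot relations reduce a dotted sphere or theta foam to ones of degree at most $0$. The same holds for the suspension of the tetrahedron. Indeed, two opposite facets are either both thin or both part of the connected thick surface, so all dots can be moved to the facets along one seam. By (G2), the two evaluations agree on these three foams with arbitrary dots.

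\emph{Step 2: local relations.} Consider a relation from Section~\ref{sec:relations} among foams in a ball with boundary web $\Gamma$. Choose $\Tait(\Gamma)$ test foams into $\Gamma$ with invertible Gram matrix. Suppose that the two evaluations agree on all pairings of test foams with each other and with the terms of the relation. By (G1), the test foams then give a basis of the dual of $\Js(\Gamma;\KK)$, so the relation holds in $\Js(\Gamma;\KK)$. By functoriality it holds inside any closed foam. We apply this to the following relations, in order.
\begin{itemize}
\item Neck-cutting. The test foams are pairs of dotted disks, and the pairings are unions of spheres.
\item Bubble removal. The test foams are dotted disks, and the pairings are spheres and theta foams.
\item The first two relations in (\ref{eq:composites}). Here $\Gamma$ consists of two circles joined by two edges. The test foams are dotted copies of the identity foam of the $I$-shaped tangle. The pairings are spheres with two bubbles, theta foams, and suspensions of the tetrahedron.
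\item Vertex removal. Here $\Gamma$ is the triangular prism. The test foams are dotted copies of the side of the relation without seam vertices. The pairings are suspensions of the tetrahedron and tori with three meridian disks. Neck-cutting reduces the latter to theta foams.
\end{itemize}
Thus both evaluations satisfy these relations. Both also vanish on a foam that meets a sphere in a web with a bridge, since such a web has no Tait colorings. It remains to show that these rules and the values on spheres determine the evaluation of every foam.

\emph{Step 3: compressing the thick surface.} We may assume that each facet of $F$ is thin or thick, with one thin facet along each seam. The thick facets form a closed surface $\Sigma\subset\R^3$. If $\Sigma$ is not a union of spheres, it has a compressing disk $D$. Put $D$ in general position with respect to $F$ and extend it slightly across $\Sigma$. Near the extended disk, $F$ is the product of an interval and a piece of web. This piece contains the thick cycle $\partial D$, and all its other edges are thin.

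Clear $\partial D$ in the middle cross-section, by inserting $\zeta\zeta^*$ and $\tau^*\tau$ together with the inverses of the dots in (\ref{eq:composites}). This changes $\Sigma$ only by an isotopy. The number of inner legs is even, so at most one leg remains, on the outside. If it does, the boundary of a thin neighborhood of the extended disk meets the foam in a web with a bridge, and the evaluation is zero.

Otherwise the interior of $D$ meets the foam in thin circles. Remove them by neck-cutting, innermost first, and then neck-cut along $\partial D$. The sum of the squares of the genera of the components of $\Sigma$ decreases. So we may assume that $\Sigma$ is a union of spheres.

\emph{Step 4: removing the seams.} The thin facets are attached to $\Sigma$ along circles, and the seam vertices are the crossings of circles coming from opposite sides. Two circles on a sphere cross an even number of times. So if there is a seam vertex, some seam joins two distinct ones. Vertex removal along this seam leaves $\Sigma$ a union of spheres. We may therefore assume that the seams are disjoint circles.

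An innermost such circle bounds a disk facet in $\Sigma$. Neck-cut the adjacent thin facet along a parallel disk. This creates a bubble, and removing it removes the seam. When no seams remain, $F$ is a closed surface in $\R^3$, which neck-cutting reduces to spheres.
\end{proof}

Let $\mathcal O$ be the localization of $\Lambda$ at the maximal ideal $(T_1-1,T_2-1,T_3-1)$.

\begin{corollary}\label{cor:reducible}
Let $S$ be $\kk$ or $\mathcal O$. For reducible webs there are isomorphisms $\Js(\Gamma;S)\cong\brak{\Gamma}\otimes_{R_0}S$, compatible with the pairings and with the maps induced by foams in $\R^3$.
\end{corollary}

\begin{proof}
Over the local ring $\mathcal O$, cancel pairs of generators of the instanton complex until the differential vanishes modulo the maximal ideal. By (G2), $\Tait(\Gamma)$ generators remain, and by (G1) the remaining differential is zero. So $\Js(\Gamma;S)$ is free of rank $\Tait(\Gamma)$.

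By Theorem~\ref{thm:closed}, a foam basis of $\brak{\Gamma}$ has invertible Gram matrix in $\Js(\Gamma;S)$, and hence is a basis of it. The matrix of a cobordism in such bases is determined by evaluations of closed foams.
\end{proof}

\section{Instanton homology of the dodecahedron}\label{sec:instanton}

\begin{theorem}\label{thm:64}
We have $\dim\Js(W)=64$. In particular, Conjecture 1.2 of~\cite{KM1} is false.
\end{theorem}

We return to the webs of Section~\ref{sec:dodec}. We use Corollary~\ref{cor:reducible} to grade $\Js(\Gv)$, $\Js(\Gamma_H)$ and $\Js(\Gh)$.

\subsection{Exact triangles}\label{sec:triangles}

Let $\Gamma_X\subset\R^3$ be obtained from $W$ by replacing a neighborhood of $e$ by a crossing. In the notation of~\cite{KM2}, the webs $W,\Gamma_H,\Gh,\Gv,\Gamma_X$ are $L_0,L_1,K_0,K_1,K_2$. There are standard foams
\begin{gather}
\Gamma_H\xrightarrow{\ \upsilon\ }\Gh\xrightarrow{\ \iota\ }\Gamma_X\xrightarrow{\ g\ }\Gamma_H,\label{eq:tri1}\\
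\Gamma_X\xrightarrow{\ f\ }\Gv\xrightarrow{\ \zeta\ }W\xrightarrow{\ \rho\ }\Gamma_X.\label{eq:tri2}
\end{gather}
We use the same letters for the induced maps, and need two further results of Kronheimer and Mrowka.

\begin{enumerate}
\item[(G4)] Both sequences induce exact triangles on $\Js$ \cite[Theorem 1.2]{KM2} and on $\Js(-;\Lambda)$ \cite[Proposition 3.3]{KM3}. On $\Js$ we have $f\iota=\sigma$ and $g\rho=\tau$; these are two faces of the octahedral diagram of~\cite{KM2}. As a foam, $f\iota$ is the connected sum of $\sigma$ and a projective plane of self-intersection $+2$ (\cite[Section 7]{KM4}, \cite[Sections 4 and 5]{KM2}).
\item[(G5)] There are maps $j\colon C(\Gamma_H)\to C(\Gamma_X)$ and $j'\colon C(\Gh)\to C(\Gamma_H)$ such that $\partial j+j\partial=\iota\upsilon$ and $gj+j'\upsilon$ is chain homotopic to the identity. They count solutions of index $-1$ over one-parameter families of metrics on the foams $\iota\upsilon$ and $g\iota$.
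\end{enumerate}

\begin{rmk}
Statement (G5) is the chain-level form in which exactness is proved. The proof is written out in \cite[Section 6 ff.]{KM2} for the triangle $L_2,L_1,L_0$. That it applies directly to (\ref{eq:tri1}) is stated in the proof of \cite[Proposition 3.3]{KM3}. We record what changes in the one case that we use.

The two interior disks of the triple composite are omitted. Each double composite is then a connected sum with the foam $\Psi_1$ of~\cite{KM2} at a seam point, instead of with $\Psi_3$ at a seam vertex. The gluing data are the same in the two cases. The neck has one flat connection, whose stabilizer is the Klein four-group. The summand has one solution of least action, which is unobstructed, with $\kappa=1/32$ and holonomy $O(2)$ \cite[Lemma 4.2]{KM2}.

The fifth side of the pentagon of metrics splits off a ball containing both omitted disks, so the boundary and the complement of this ball are unchanged. The boundary web consists of two circles joined by two edges, and its flat connections form an interval. At either end of the fifth side, removing $\Psi_1$ leaves an annulus with two half-disks, which has a unique flat connection. The two annuli match up the arcs of the two circles in opposite ways. So these connections restrict to the two different endpoints of the interval, and the restriction map over the fifth side has degree one modulo two. This gives the identity map in (G5).
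\end{rmk}

\subsection{A complex with zero differential}

\begin{prop}\label{prop:perfect}
There are arbitrarily small perturbations for which the differential of $C(\Gh)$ is zero.
\end{prop}

\begin{proof}
We show that the unperturbed critical set is Morse--Bott and has a Morse function with $48$ critical points. Holonomy perturbations approximate any function on a compact submanifold of the configuration space (\cite[Section 3]{KM5}, \cite[Section 3]{KM1}). So there will be arbitrarily small regular perturbations with $48$ generators. Since $\dim\Js(\Gh)=48$, the differential then vanishes.

The critical set is the space of homomorphisms $\pi_1(S^3\setminus\Gh)\to SO(3)$ that send meridians to involutions. The kernel of the Hessian is the solution space of the linearized conditions. The group is free on the loops that cross the sphere of the web at one face and return through the fixed face $u'$. Two points of $SO(3)=\R P^3$ differ by an involution exactly when they are orthogonal lines in $\R^4$. So a critical point assigns a line in $\R^4$ to each face, with $u'$ fixed and with adjacent faces orthogonal. We denote the line, or a vector spanning it, by the name of the face. Recall that $z$ is the merged face $l=r$.

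The critical set fibers homogeneously over the manifold of flags $(l',r')$ in $u'^{\perp}$. We study the fiber where $l'=\ee_1$, $r'=\ee_2$ and $u'=\ee_3$. The spans of $\{z,u'\}$ and $\{a,c\}$ are orthogonal in the three-dimensional space $u^\perp$. Hence $z=u'$ or $a=c$. In the same way $z=v'$ or $b=d$. If $z=u'$ and $b=d$, then $b=\ee_4$ and so $v'=\ee_3$. If $z=v'$ and $a=c$, then $a=\ee_4$ and so $z=\ee_3$. This leaves two cases.

\emph{Case 1: $z=u'=v'$.} All other lines lie in $\ee_3^\perp$. The pair $(a,c)$ ranges over a torus and determines $b$ and $d$. The line $u$ is determined unless $a=c=\ee_4$. Near that point write $a=\ee_4+\alpha\ee_2$ and $c=\ee_4+\beta\ee_1$. The equations for $u$ are
\[
u_4+\alpha u_2=0,\qquad u_4+\beta u_1=0 .
\]
They are transverse and define the real blow-up of the point. The same holds for $v$ at the point $b=d=\ee_4$, which is a different point of the torus. So we obtain a torus blown up at two points.

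We check that first-order deformations preserve $z=u'=v'$. The linearized equations give
\[
\dot z\perp a,c,u,\qquad \dot z-\dot v'\perp b,d,v,\qquad \dot v'\in\R\ee_4 .
\]
If $a\ne c$, then $a,c,u$ span $\ee_3^\perp$, so $\dot z=0$. In this case $b$ and $d$ are not both orthogonal to $\ee_4$, so $\dot v'=0$. If $a=c=\ee_4$, then $b,d,v$ span $\ee_3^\perp$, so $\dot z=\dot v'$. This vector is both parallel and orthogonal to $\ee_4$, and vanishes.

\emph{Case 2: $a=c$ and $b=d$.} Then $a=c=v'=\ee_4$ and $b=d=\ee_3$. The line $z$ is arbitrary in the plane of $\ee_1,\ee_2$, and $u=v$ is its orthogonal in that plane. So we obtain a circle.

In a first-order deformation we have $\dot a\in\R\ee_2$, $\dot c\in\R\ee_1$ and $\dot a-\dot c\perp z,u$. So $\dot a=\dot c=0$. Then $\dot b\in\R\ee_2$, $\dot d\in\R\ee_1$ and $\dot b-\dot d\perp z,v$. So $\dot b=\dot d=0$. It follows that $\dot v'=0$ and that the deformation is tangent to the circle.

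Thus the critical set is Morse--Bott. The flag manifold, the twice blown-up torus and the circle have Morse functions with $6$, $6$ and $2$ critical points. Pull back the first function and perturb it along the critical fibers by the other two. This gives a Morse function with $6(6+2)=48$ critical points.
\end{proof}

\subsection{The connecting map}

In this subsection kernels and cokernels refer to maps on $\Js$. By (G4) we have $\im g=\ker\upsilon$ and $f(\ker g)=\im\sigma$. So there is a well-defined map
\[
\theta\colon\ker\upsilon\longrightarrow\coker\sigma,\qquad \theta(g(y))=f(y)\bmod\im\sigma .
\]
Its image is $\ker\zeta/\im\sigma$. It vanishes on $\im\tau$, because $\tau=g\rho$ and $f\rho=0$.

\begin{lemma}\label{lem:action}
The map $\theta$ sends an element of degree $s$ to a sum of elements of degree at most $s+1$.
\end{lemma}

\begin{proof}
Use a perturbation for $\Gh$ as in Proposition~\ref{prop:perfect}. Represent the element by the cycle $y\in C(\Gamma_H)$ defined by a sum of foams of degree $s$. The chain $\upsilon y$ is a boundary, and hence is zero. By (G5), $jy$ is a cycle and $gjy$ is homologous to $y$. So $\theta[y]$ is represented by $fjy$.

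Suppose that $[fjy]$ has a nonzero component of degree $m$. The pairing on $\Js(\Gv)$ is perfect and graded, so some foam $V$ from $\Gv$ to the empty web, of degree $-m$, is nonzero on $[fjy]$. Then the chain-level composite $VfjY$ is nonzero for one of the foams $Y$ making up $y$. Hence there are solutions on the successive cobordisms with matching limits. After cutting down by the dots, each has index $0$, except for the one counted by $j$, which has index $-1$.

Only finitely many cobordisms are involved. So we may assume that the perturbations were chosen small enough for the total action $\kappa$ of these solutions to exceed $-1/16$.

Index and action are additive, and the solutions concatenate to a connection for the closed foam $Vf\iota\upsilon Y$. By (G4), this foam is the connected sum of $F=V\sigma\upsilon Y\subset\R^3$ and a projective plane. That summand lowers the Euler characteristic by $1$ and raises the self-intersection by $2$, so it does not change the dimension in (G3). Thus (\ref{eq:dimension}) gives $8\kappa-\frac12\deg F=-1$, that is,
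\[
s+3-m=\deg F=2+16\kappa>1 .
\]
Hence $m\le s+1$.
\end{proof}

\begin{prop}\label{prop:theta}
We have $\dim\coker\sigma=25$, $\dim\ker\upsilon=37$ and $\theta=0$.
\end{prop}

\begin{proof}
As in the proof of Theorem~\ref{thm:W}, write
\begin{align*}
N_1&=F_1\oplus R_0n_1, & M_1&=F_1\oplus\mm n_1,\\
N_2&=F_2\oplus R_0n_5, & M_2&=F_2\oplus\mm n_5,
\end{align*}
with $F_1$ and $F_2$ graded free of ranks $23$ and $35$. Let $S$ be $\kk$ or $\mathcal O$, and let a subscript $S$ denote the map on $\Js(-;S)$. Proposition~\ref{prop:presentations}, Corollary~\ref{cor:reducible} and duality give
\begin{equation}\label{eq:identify}
\coker\sigma_S=M_1\otimes_{R_0}S,\qquad \ker\upsilon_S=\Hom_{R_0}(M_2,S).
\end{equation}
Since $\mm\otimes\kk$ has the basis $w_2,w_3$, the dimensions over $\kk$ are $25$ and $37$.

Note that $L=\ker\epsilon$ projects onto each of the orthogonal summands $N_1$ and $N_2$. This has two consequences.

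First, take an element of $\ker\zeta_S$. Its image under $\zeta$ pairs to zero with every foam into $W$. By Theorem~\ref{thm:closed} these pairings are computed by the perfect form on $N_1\otimes S$. So
\begin{equation}\label{eq:kernel}
\ker\zeta_S/\im\sigma_S\ \subset\ \ker(M_1\otimes S\to N_1\otimes S).
\end{equation}
Let $\xi_2$ and $\xi_3$ be the classes of $w_2n_1$ and $w_3n_1$ in $M_1\otimes S$. For $S=\kk$, the right side of (\ref{eq:kernel}) has the basis $\xi_2,\xi_3$. Since $\zeta$ has degree $1$, these elements have degrees $0$ and $2$ in $\coker\sigma$. For $S=\mathcal O$, the right side is $\mathcal O\xi_3$, because $w_3$ maps to zero and $w_2$ maps to a nonzero element of the domain $\mathcal O$.

Second, the image under $\tau$ of a foam $U$ into $W$ corresponds in (\ref{eq:identify}) to the functional $([U],-)$ on $M_2$. So $\im\tau$ contains all functionals $M_2\to\kk$ that extend to $N_2$, that is, all those that vanish on $\mm n_5$. Let $\eta_2$ and $\eta_3$ be the functionals that vanish on $F_2$ and are dual to $w_2n_5$ and $w_3n_5$. Together with $\im\tau$ they span $\ker\upsilon$. The elements $w_2n_5$ and $w_3n_5$ come from degrees $0$ and $2$ in $\brak{\Gamma_H}$, so $\eta_2$ and $\eta_3$ have degrees $0$ and $-2$.

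Thus $\theta$ is determined by $\theta(\eta_2)$ and $\theta(\eta_3)$, which lie in the span of $\xi_2$ and $\xi_3$. Lemma~\ref{lem:action} gives
\[
\theta(\eta_3)=0,\qquad \theta(\eta_2)\in\kk\,\xi_2 .
\]

The ideal $\mm$ has generators $w_2,w_3$ and the single relation $w_3\cdot w_2=w_2\cdot w_3$. Since $w_3$ is zero in $\mathcal O$, the assignment $w_2\mapsto1$, $w_3\mapsto0$ defines an $R_0$-linear map $\mm\to\mathcal O$. So $\eta_2$ lifts to $\ker\upsilon_{\mathcal O}$. The triangles (\ref{eq:tri1}) and (\ref{eq:tri2}) remain exact over the localization $\mathcal O$. Hence the lift is $g(y)$ for some $y\in\Js(\Gamma_X;\mathcal O)$, and $f(y)\in\ker\zeta_{\mathcal O}$. By (\ref{eq:kernel}), the class of $f(y)$ lies in $\mathcal O\xi_3$. Reducing coefficients to $\kk$ gives $\theta(\eta_2)\in\kk\,\xi_3$. Therefore $\theta(\eta_2)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:64}]
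By Lemma~\ref{lem:ranks} and Proposition~\ref{prop:theta}, the map $\upsilon$ has rank $72-37=35$, and $\sigma$ has rank $36-25=11$. The triangle (\ref{eq:tri1}) gives
\[
\dim\Js(\Gamma_X)=72+48-2\cdot35=50 .
\]
Since $\theta=0$, we have $\im f=\im\sigma$, so $f$ has rank $11$. The triangle (\ref{eq:tri2}) gives
\[
\dim\Js(W)=50+36-2\cdot11=64 .\qedhere
\]
\end{proof}

The functor $\Js$ is multiplicative under split unions \cite[Corollary 4.4]{KM1}. Taking disjoint copies of $W$ gives the following.

\begin{corollary}
The ratio $\dim\Js(\Gamma)/\Tait(\Gamma)$ is unbounded on Tait colorable planar webs.
\end{corollary}

To deduce the four-color theorem from the nonvanishing theorem of~\cite{KM1}, one only needs to know that $\Js$ vanishes on planar webs without Tait colorings. Our results leave room for a direct proof of that statement, but show that it cannot come from an equality, or from a linear bound, between the two numbers.

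\begin{thebibliography}{KM19b}

\bibitem[Boo19]{Bo1}
David Boozer.
\newblock Computer bounds for Kronheimer--Mrowka foam evaluation, 2019.
\newblock arXiv:1908.07133.

\bibitem[Boo23]{Bo2}
David Boozer.
\newblock The combinatorial and gauge-theoretic foam evaluation functors are not the same, 2023.
\newblock arXiv:2304.07659.

\bibitem[FS92]{FS}
Ronald Fintushel and Ronald~J. Stern.
\newblock Integer graded instanton homology groups for homology three-spheres.
\newblock {\em Topology}, 31(3):589--604, 1992.

\bibitem[KM11a]{KM4}
Peter~B. Kronheimer and Tomasz~S. Mrowka.
\newblock Khovanov homology is an unknot-detector.
\newblock {\em Publ. Math. IH\'ES}, 113:97--208, 2011.

\bibitem[KM11b]{KM5}
Peter~B. Kronheimer and Tomasz~S. Mrowka.
\newblock Knot homology groups from instantons.
\newblock {\em J. Topol.}, 4(4):835--918, 2011.

\bibitem[KM16]{KM2}
Peter~B. Kronheimer and Tomasz~S. Mrowka.
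\newblock Exact triangles for $SO(3)$ instanton homology of webs.
\newblock {\em J. Topol.}, 9(3):774--796, 2016. arXiv:1508.07207.

\bibitem[KM19a]{KM1}
Peter~B. Kronheimer and Tomasz~S. Mrowka.
\newblock Tait colorings, and an instanton homology for webs and foams.
\newblock {\em J. Eur. Math. Soc.}, 21(1):55--119, 2019. arXiv:1508.07205.

\bibitem[KM19b]{KM3}
Peter~B. Kronheimer and Tomasz~S. Mrowka.
\newblock A deformation of instanton homology for webs.
\newblock {\em Geom. Topol.}, 23(3):1491--1547, 2019. arXiv:1710.05002.

\bibitem[KR20]{KR2}
Mikhail Khovanov and Louis-Hadrien Robert.
\newblock Conical $SL(3)$ foams, 2020.
\newblock arXiv:2011.11077.

\bibitem[KR21]{KR1}
Mikhail Khovanov and Louis-Hadrien Robert.
\newblock Foam evaluation and Kronheimer--Mrowka theories.
\newblock {\em Adv. Math.}, 376:107433, 2021. arXiv:1808.09662.

\bibitem[RW17]{RW}
Louis-Hadrien Robert and Emmanuel Wagner.
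\newblock A closed formula for the evaluation of $\mathfrak{sl}_N$-foams, 2017.
\newblock arXiv:1702.04140.

\end{thebibliography}

\end{document}
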